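\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\cat}{\operatorname{cat}}
\newcommand{\ball}{\operatorname{ball}}

\begin{document}

\title{Homotopy invariance of the ball category of closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ball category of a closed $m$-manifold is the least number of copies of $\R^m$ needed to cover it. Singhof proved in 1979 that it equals the Lusternik--Schnirelmann category when the latter is large relative to the dimension and connectivity. In general the two numbers differ. We prove that the ball category is nevertheless a homotopy invariant of closed smooth or PL manifolds, with one case left undecided: for odd $m\ge5$ and nontrivial free fundamental group, we do not separate the values $3$ and $4$. In particular, invariance holds for all even-dimensional manifolds and all simply connected manifolds. The homotopy equivalence need not be simple or tangential. The proof characterizes the existence of a cover by a given number of balls through a condition on homotopies. It also shows that the ball category of every closed PL manifold exceeds its Lusternik--Schnirelmann category by at most one, which is optimal.
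\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Let $M$ be a closed connected manifold of dimension $m\ge1$. Its \emph{ball category} $\ball(M)$ is the least number of open subsets homeomorphic to $\R^m$ that cover $M$. Its \emph{Lusternik--Schnirelmann category} $\cat(M)$ is the least number of open subsets that cover $M$ and are \emph{categorical}, that is, null-homotopic in $M$. We count sets in both definitions, so both numbers equal $2$ for a sphere. One has
\[
\cat(M)\le\ball(M)\le m+1,
\]
and a smooth function on $M$ has at least $\ball(M)$ critical points \cite{Luft,Ta,CLOT}. The smooth version of the ball category is also the topological term in the estimates of Rudyak and Schlenk for the size of a Darboux atlas \cite{RuS}. See \cite[\S6]{Ru} for further discussion.

The Lusternik--Schnirelmann category is a homotopy invariant because a homotopy equivalence pulls categorical sets back to categorical sets. The preimage of a ball, on the other hand, need not lie in any ball. Covering numbers defined by intrinsic properties of the sets often fail to be homotopy invariant. Fox showed this for covers of polyhedra by contractible sets \cite{Fox}; see also \cite{CM}. The ball category is sometimes listed among these failures \cite{Iw2}, and for open manifolds it is one, as the Whitehead manifold shows.

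For closed manifolds the main positive result is due to Singhof \cite{Si}. If $M$ is a $p$-connected PL manifold with $m\ge4$ and $\cat(M)\ge3$, then
\begin{equation}\label{eq:singhof}
\ball(M)=\cat(M)\qquad\text{provided that}\qquad \cat(M)\ge\frac{m+p+4}{2(p+1)}.
\end{equation}
He replaces a categorical cover by a \emph{filling}, a decomposition into codimension $0$ submanifolds that meet generically, and trades handles until each piece is thin enough to fit in a ball. Sadykov \cite{Sa} recently resumed this program and determined which nondecreasing bounds on the handle indices of the pieces and their intersections can be achieved on all PL manifolds of a given dimension.

No improvement in handle trading can remove the hypothesis from \eqref{eq:singhof}. The manifolds of Iwase \cite{Iw} and of Lambrechts, Stanley, and Vandembroucq \cite{LSV}, whose category does not drop when a point is deleted, satisfy $\ball(M)>\cat(M)$; see \S\ref{s:ls}. This leaves the question behind Singhof's theorem: does the homotopy type of a closed manifold determine how many balls are needed to cover it? To our knowledge, the question was open even for simply connected manifolds. We answer it affirmatively, apart from the one case described in Corollary~\ref{c:invariance}.

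\subsection{Main theorem and consequences}
Let $\Delta\subset M$ be a closed $m$-ball. We say that an open cover $(U_1,\ldots,U_\ell)$ of $M$ is \emph{anchored at $\Delta$} if there are open sets $O_i\subseteq U_i\cap\Int\Delta$, called \emph{anchors}, with the following properties.
\begin{enumerate}
\item[(A1)] Every point outside $O_1\cup\cdots\cup O_\ell$ lies in $U_i$ for at least two indices $i$.
\item[(A2)] For each $i$ there is a homotopy $H_t\colon U_i\to M$ from the inclusion to a map into $\Int\Delta$ such that every $H_t$ fixes $O_i$ pointwise and takes $U_i\setminus O_i$ into $M\setminus O_i$.
\end{enumerate}
Empty sets are allowed. The maps $H_t$ need not be injective, and the topology of the sets $U_i$ is unrestricted.

\begin{theorem}[Main theorem]\label{th:main}
Let $M$ be a closed connected PL manifold of dimension $m\ge4$, and let $\ell\ge3$. If $m$ is odd and $M$ is not simply connected, assume that $\ell\ge4$. Then the following conditions are equivalent:
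\begin{enumerate}
\item[\textup{(i)}] $M$ is covered by the interiors of $\ell$ PL $m$-balls.
\item[\textup{(ii)}] $\ball(M)\le\ell$.
\item[\textup{(iii)}] $M$ is homotopy equivalent to a closed topological manifold $M'$ with $\ball(M')\le\ell$.
\item[\textup{(iv)}] $M$ has an open cover by $\ell$ sets that is anchored at a PL ball.
\end{enumerate}
If the PL structure comes from a smooth structure, they are also equivalent to:
\begin{enumerate}
\item[\textup{(v)}] $M$ is covered by $\ell$ open sets diffeomorphic to $\R^m$.
\end{enumerate}
\end{theorem}

Thus, in this range, it does not matter whether one counts topological, PL, or smooth balls. The principal implication is $\textup{(iii)}\Rightarrow\textup{(i)}$. It involves no assumption on orientability, Whitehead torsion, or normal invariants.

\begin{corollary}[Homotopy invariance]\label{c:invariance}
Let $M$ and $M'$ be homotopy equivalent closed connected smooth or PL manifolds of dimension $m$. Then
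\[
\ball(M)=\ball(M'),
\]
except possibly when all of the following hold: $m\ge5$ is odd, $\pi_1(M)$ is a nontrivial free group, and the two numbers are $3$ and $4$.
\end{corollary}

We do not know whether the exceptional case occurs. The theorem also gives the sharp form of \eqref{eq:singhof} with no hypothesis on dimension or connectivity.

\begin{corollary}\label{c:ls}
Every closed connected PL manifold $M$ of positive dimension satisfies
\[
\cat(M)\le\ball(M)\le\cat(M)+1,
\]
and both values occur.
\end{corollary}

\begin{example}[Homotopy products of spheres]
Let $M$ be a closed PL manifold homotopy equivalent to $S^{n_1}\times\cdots\times S^{n_r}$, where $r\ge2$ and every $n_i\ge2$. The product itself carries a function with $r+1$ critical points \cite{Ta}, so it is covered by $r+1$ balls. Theorem~\ref{th:main} and the cup-length bound give $\ball(M)=r+1$, whatever the characteristic classes of $M$ are. The hypothesis of \eqref{eq:singhof} fails as soon as one factor has much larger dimension than another.
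\end{example}

\subsection{Outline of the paper and relation to earlier work}
In \S\ref{s:prelim} we collect criteria for a compact set to lie in a ball. They rest on general position and on Stallings' method of stretching a neighborhood of a skeleton toward the dual skeleton \cite{St}. Montejano \cite{Mo} used skeleta and their duals to shorten Singhof's proof, and the same splitting is the two-block case of the canonical fillings in \cite[\S5]{Sa}.

The new idea is to treat the points covered once separately from those covered at least twice. In \S\ref{s:anchored} we show that, in any cover by balls, the points covered once lie together in a single ball at which the cover is anchored. In \S\ref{s:transfer} we pull an anchored cover back along a homotopy equivalence that is a homeomorphism over this ball.

In \S\ref{s:sufficiency} we recover balls from an anchored cover. Where the cover is double, we can afford to delete a polyhedron of about half the dimension from every set. What remains of each set is a neighborhood of a polyhedron of dimension less than $m/2$ attached to a part of its anchor. For such a polyhedron, the homotopy in (A2) can be replaced by an isotopy. The proofs of Theorem~\ref{th:main} and Corollary~\ref{c:invariance} conclude that section.

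In \S\ref{s:ls} we prove Corollary~\ref{c:ls}. There we add one set to a cover to make it double. This device goes back to Ostrand \cite{Os} and was used in Lusternik--Schnirelmann theory by Dranishnikov \cite{Dr}, among others.

Our balls are allowed to overlap. Takens \cite{Ta} and Sadykov and Trunov \cite{ST} relate the minimal number of critical points to fillings by balls with disjoint interiors, and \cite{ST} uses the term ball category for the resulting number. We make no invariance claim for that number.

\section{PL preliminaries}\label{s:prelim}

Throughout this section $M$ is a closed connected PL manifold of dimension $m\ge4$, and
\[
a=\lfloor m/2\rfloor-1 .
\]
Thus $a\ge1$, and $m$ equals $2a+2$ or $2a+3$. We follow \cite{RS} for derived neighborhoods, regular neighborhoods, and collapses, and write $X\searrow X_0$ when $X$ collapses to $X_0$.

We use two standard forms of general position; see \cite[Chapter 5]{RS} and \cite[Chapter 6]{Ze}. First, given finitely many compact subpolyhedra $X_\alpha$ and $Y_\beta$ of $M$, there are PL homeomorphisms $h$ of $M$ arbitrarily close to the identity such that
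\[
\dim\bigl(h(X_\alpha)\cap Y_\beta\bigr)\le\dim X_\alpha+\dim Y_\beta-m
\]
for all $\alpha$ and $\beta$. Second, a map from a polyhedron of dimension less than $m/2$ to a PL $m$-manifold can be approximated by a PL embedding, without changing it on a closed subpolyhedron where it is already a proper PL embedding. We also use the unknotting theorem in the trivial range.

\begin{theorem}[{\cite{BK}, \cite[\S4.1]{DV}}]\label{th:unknot}
Let $Q$ be a PL $m$-manifold without boundary and $K$ a polyhedron with $2\dim K+2\le m$. Suppose that two proper PL embeddings $j_0,j_1\colon K\to Q$ are joined by a homotopy that is stationary outside a compact subset of $K$. Then $j_1=h\circ j_0$ for a compactly supported PL homeomorphism $h$ of $Q$.
\end{theorem}

We call a compact subset of $M$ \emph{engulfable} if it lies in the interior of a PL $m$-ball in $M$. This property passes to compact subsets and is preserved by PL homeomorphisms of $M$.

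\begin{lemma}\label{l:engulf}
Let $\Delta\subset M$ be a PL $m$-ball, let $P\subset\Int\Delta$ be a compact subpolyhedron of any dimension, and let $K\subset M$ be a compact subpolyhedron with $\dim K\le a$. Suppose that the inclusion $K\setminus P\to M\setminus P$ is homotopic to a map into $\Int\Delta\setminus P$ by a homotopy that is stationary outside a compact subset of $K\setminus P$. Then $P\cup K$ is engulfable.
\end{lemma}

\begin{proof}
The final map of the homotopy agrees with the inclusion near $P$. Since $2a<m$, a small further homotopy, stationary on a smaller neighborhood of $P$, makes it a PL embedding into $\Int\Delta\setminus P$. This embedding is proper as a map to $Q=M\setminus P$. Apply Theorem~\ref{th:unknot} in $Q$, and extend the resulting homeomorphism by the identity on $P$. We obtain a PL homeomorphism of $M$ that takes $P\cup K$ into $\Int\Delta$.
\end{proof}

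\begin{lemma}\label{l:enlarge}
Let $X\subset M$ be an engulfable compact subpolyhedron.
\begin{enumerate}
\item[\textup{(a)}] Every compact subpolyhedron $X'$ with $X'\searrow X$ is engulfable.
\item[\textup{(b)}] If $G\subset M$ is finite, then $X\cup G$ is engulfable. If $M$ is simply connected, the same holds for every compact subpolyhedron $G$ of dimension at most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta$ be a PL ball with $X\subset\Int\Delta$. A regular neighborhood of $X'$ collapses to $X$, and is therefore a regular neighborhood of $X$ \cite[Corollary 3.30]{RS}. By the uniqueness theorem \cite[Theorem 3.24]{RS}, an ambient PL isotopy takes it onto a regular neighborhood of $X$ inside $\Int\Delta$. This proves (a).

For (b), choose a smaller concentric PL ball $P\subset\Int\Delta$ containing $X$. Both $M\setminus P$ and $\Int\Delta\setminus P$ are connected, and $M\setminus P$ is simply connected if $M$ is. In either case the pair $(M\setminus P,\Int\Delta\setminus P)$ is $(\dim G)$-connected. Hence $G\setminus P$ can be deformed into $\Int\Delta\setminus P$ within $M\setminus P$, keeping its part near $P$ fixed. Since $\dim G\le a$, Lemma~\ref{l:engulf} shows that $P\cup G$ is engulfable.
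\end{proof}

The next lemma says that a set satisfying (A2) becomes engulfable once a polyhedron of about half the dimension is removed. The removed polyhedron can be kept away from a prescribed compact part of the anchor.

\begin{lemma}\label{l:skeleton}
Let $\Delta\subset M$ be a PL $m$-ball, and let $U$ and $O\subseteq U\cap\Int\Delta$ be open sets admitting a homotopy as in \textup{(A2)}. Let $P\subseteq Y$ be compact subpolyhedra with $P\subseteq O$ and $Y\subseteq U$. Then there is a compact subpolyhedron $Z\subseteq M\setminus P$ with $\dim Z\le m-a-1$ such that every compact subset of $Y\setminus Z$ is engulfable.
\end{lemma}

\begin{proof}
Choose a triangulation $T$ of $M$ in which $P$ and $Y$ are subcomplexes, and let $K$ be the $a$-skeleton of $Y$. The homotopy in (A2) fixes $K\cap O$ and keeps the compact set $K\setminus O$ outside $O$. It therefore restricts to a homotopy of $K\setminus P$ in $M\setminus P$ as in Lemma~\ref{l:engulf}. Thus $P\cup K$ lies in the interior of a PL ball $B$.

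Let $L$ be the union of $P$ and the $a$-skeleton of $T$. Let $Z$ be the subcomplex of the barycentric subdivision $T'$ spanned by the barycenters of the simplices not in $L$. These simplices have dimensions between $a+1$ and $m$, so $\dim Z\le m-a-1$. Moreover, $Z$ is disjoint from $L$, and hence from $P$.

Every simplex of $T'$ is the join of a face in $L$ and a face in $Z$, one of which may be empty. Hence there is a simplicial map $\lambda\colon T'\to[0,1]$ with $\lambda^{-1}(0)=L$ and $\lambda^{-1}(1)=Z$. Put $Y_s=Y\cap\lambda^{-1}[0,s]$. Since $Y_0=P\cup K$, we have $Y_s\subset\Int B$ for some $s\in(0,1)$.

A compact subset of $Y\setminus Z$ lies in $Y_{s'}$ for some $s'\in(0,1)$. Form two derived subdivisions of $T'$, placing the new vertices of the simplices on which $\lambda$ is nonconstant at the levels $s'$ and $s$, respectively. The canonical isomorphism between these subdivisions is a PL homeomorphism of $M$. It preserves every simplex of $T'$ and takes $\lambda^{-1}[0,s']$ onto $\lambda^{-1}[0,s]$. It therefore takes $Y_{s'}$ onto $Y_s$, so $Y_{s'}$ is engulfable.
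\end{proof}

\section{Anchoring a cover by balls}\label{s:anchored}

In a cover by open balls, the set of points covered only by the $i$-th ball is not moved by a homeomorphism supported in any other ball. This allows us to shrink these sets one after another.

\begin{proposition}\label{prop:anchor}
Let $M$ be a closed connected topological manifold of dimension $m\ge2$ with $\ball(M)\le\ell$, and let $\Delta\subset M$ be a closed $m$-ball. Then $M$ has an open cover by $\ell$ sets that is anchored at $\Delta$.
\end{proposition}

\begin{proof}
Since empty sets may be added to an anchored cover, we may assume that $\ell=\ball(M)$. Let $B_1,\ldots,B_\ell$ be open balls covering $M$, and put
\[
A_i=M\setminus\bigcup_{j\ne i}B_j .
\]
This is a compact subset of $B_i$, and it is nonempty because the cover is minimal. Choose $p_i\in A_i$. Homeomorphisms of $M$ act transitively on $\ell$-tuples of distinct points. After applying one to the whole cover, we may assume that every $p_i$ lies in $\Int\Delta$.

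\medskip
\noindent\emph{Step 1. The anchors.}
Identify $B_i$ with $\R^m$, and write $B_i(r)$ for the open ball of radius $r$ about the origin. Choose the identification so that $p_i$ is the origin and $A_i\subset B_i(1)$. Put
\[
O_i=B_i(1)\setminus\bigcup_{j\neq i}\overline{B_j(3)} .
\]
Then $O_i$ is an open neighborhood of $A_i$. In particular, every point outside $O_1\cup\cdots\cup O_\ell$ lies in at least two of the balls $B_i$.

\medskip
\noindent\emph{Step 2. A ball containing all anchors.}
Choose a radial homeomorphism $g_i$ of $B_i$, supported in $\overline{B_i(3)}$, such that
\[
g_i\bigl(B_i(2)\bigr)\subseteq O_i\cap\Int\Delta .
\]
Extend it to $M$ by the identity. It is isotopic to the identity through homeomorphisms supported in $\overline{B_i(3)}$, and these fix $O_j$ pointwise for every $j\ne i$. Put $h_0=\mathrm{id}$ and $h_i=g_i\circ\cdots\circ g_1$, and let $\Delta^*=h_\ell^{-1}(\Delta)$. Since $g_{i+1},\ldots,g_\ell$ fix $O_i$, we have
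\[
h_\ell\bigl(h_{i-1}^{-1}(B_i(2))\bigr)
=(g_\ell\circ\cdots\circ g_{i})\bigl(B_i(2)\bigr)
=g_i\bigl(B_i(2)\bigr)\subseteq\Int\Delta .
\]
Therefore
\begin{equation}\label{eq:inside}
h_{i-1}^{-1}\bigl(B_i(2)\bigr)\subseteq\Int\Delta^* .
\end{equation}
The homeomorphism $h_{i-1}$ is isotopic to the identity relative to $O_i$, because each of $g_1,\ldots,g_{i-1}$ is. In particular, \eqref{eq:inside} gives $O_i\subseteq\Int\Delta^*$.

\medskip
\noindent\emph{Step 3. The homotopies.}
Shrink $B_i$ radially into $B_i(2)$ through embeddings fixed on $B_i(1)$. Follow this by the isotopy from the identity to $h_{i-1}^{-1}$ relative to $O_i$. By \eqref{eq:inside}, the resulting homotopy ends in $\Int\Delta^*$. Each stage is injective and fixes $O_i$ pointwise, so it takes $B_i\setminus O_i$ into $M\setminus O_i$.

Thus $(B_1,\ldots,B_\ell)$ is anchored at $\Delta^*$. Its image under $h_\ell$ is anchored at $\Delta$.
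\end{proof}

\section{Transfer along a homotopy equivalence}\label{s:transfer}

We need the degree one case of the theorem of Hopf and Epstein on the geometric degree.

\begin{theorem}[{\cite[Theorem 4.1]{Ep}}]\label{th:epstein}
A map $M\to M'$ of absolute degree one between closed connected topological manifolds of dimension $m\ge3$ is homotopic to a map $f$ that restricts to a homeomorphism $f^{-1}(D)\to D$ for some open $m$-ball $D\subset M'$.
\end{theorem}

A homotopy equivalence of closed manifolds has absolute degree one, whether or not the manifolds are orientable.

\begin{proposition}\label{prop:transfer}
Let $M$ be a closed connected PL manifold of dimension $m\ge3$ that is homotopy equivalent to a closed topological manifold $M'$ with $\ball(M')\le\ell$. Then $M$ has an open cover by $\ell$ sets that is anchored at a PL ball.
\end{proposition}

\begin{proof}
Choose a homotopy equivalence $f\colon M\to M'$ and an open ball $D$ as in Theorem~\ref{th:epstein}. Let $\Delta\subset f^{-1}(D)$ be a PL $m$-ball, and put
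\[
\Delta'=f(\Delta),\qquad W=M\setminus\Int\Delta,\qquad W'=M'\setminus\Int\Delta'.
\]
Then $W$ and $W'$ are compact manifolds, and $f$ restricts to a map $f_0\colon W\to W'$ that is a homeomorphism on the boundaries.

\medskip
\noindent\emph{A homotopy inverse relative to the ball.}
Since $m\ge3$, the inclusions $W\subset M$ and $W'\subset M'$ induce isomorphisms of fundamental groups, and hence so does $f_0$. Consider homology with coefficients in $\mathbb Z[\pi_1M]$. The map $f$ induces an isomorphism $H_*(M)\to H_*(M')$ and, by excision, an isomorphism $H_*(M,W)\to H_*(M',W')$. By the five lemma and Whitehead's theorem, $f_0$ is a homotopy equivalence.

The inclusions of the boundaries are cofibrations, so $f_0$ is a homotopy equivalence relative to the boundary. That is, there is a map $g_0\colon W'\to W$, inverse to $f_0$ on the boundary, such that $g_0f_0$ is homotopic to the identity of $W$ relative to $\partial W$. Extend $g_0$ to $g\colon M'\to M$ by $(f|\Delta)^{-1}$. We obtain a homotopy $J_t\colon M\to M$ from the identity to $gf$ that fixes $\Delta$ pointwise and takes $W$ into $W$.

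\medskip
\noindent\emph{The pulled back cover.}
By Proposition~\ref{prop:anchor}, $M'$ has a cover $(U_1',\ldots,U_\ell')$ anchored at $\Delta'$, with anchors $O_i'$. Put
\[
U_i=f^{-1}(U_i'),\qquad O_i=f^{-1}(O_i')\subseteq\Int\Delta .
\]
Condition (A1) is inherited by preimages. To check (A2), let $H'_t$ be the homotopy given for $U'_i$, and concatenate $J_t|U_i$ with $g\circ H'_t\circ f|U_i$. This homotopy starts at the inclusion, ends in $g(\Int\Delta')=\Int\Delta$, and fixes $O_i$ pointwise. Finally,
\[
J_t^{-1}(O_i)=O_i,\qquad g^{-1}(O_i)=O_i',\qquad (H_t')^{-1}(O_i')=O_i',\qquad f^{-1}(O_i')=O_i,
\]
so it keeps $U_i\setminus O_i$ outside $O_i$.
\end{proof}

\section{Sufficiency of the anchoring conditions}\label{s:sufficiency}

\begin{theorem}\label{th:sufficiency}
Let $M$ and $\ell$ be as in Theorem~\ref{th:main}. If $M$ has an open cover $(U_1,\ldots,U_\ell)$ anchored at a PL ball, then $M$ is covered by the interiors of $\ell$ PL $m$-balls.
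\end{theorem}

\begin{proof}
It suffices to cover $M$ by $\ell$ engulfable compact sets. Let $O_1,\ldots,O_\ell$ be the anchors.

\medskip
\noindent\emph{Step 1. Removing the dual skeleta.}
By (A1), the open sets $O_i$ and $U_i\cap U_j$, where $i\ne j$, cover $M$. By compactness, there are compact subpolyhedra $P_i\subseteq Y_i$ with $P_i\subseteq O_i$ and $Y_i\subseteq U_i$ such that
\begin{equation}\label{eq:double}
M=\bigcup_i\Int P_i\ \cup\ \bigcup_{i\ne j}\bigl(\Int Y_i\cap\Int Y_j\bigr).
\end{equation}
Here interiors are taken in $M$. Lemma~\ref{l:skeleton} gives compact subpolyhedra $Z_i$ of dimension at most $m-a-1$ such that
\begin{equation}\label{eq:good}
Z_i\cap P_i=\emptyset,\qquad\text{and every compact subset of $Y_i\setminus Z_i$ is engulfable.}
\end{equation}
From now on we use only \eqref{eq:double}, \eqref{eq:good}, and the bound on $\dim Z_i$.

\medskip
\noindent\emph{Step 2. The uncovered set.}
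These properties persist if each triple $(Y_i,P_i,Z_i)$ is moved by its own sufficiently small PL homeomorphism of $M$. Let $F_i=Y_i\setminus\Int Y_i$, a polyhedron of dimension at most $m-1$. Move the triples one at a time, putting $Z_i$ and $F_i$ in general position with respect to all intersections of the polyhedra $Z_j$ and $F_j$ with $j<i$. Then, for distinct $i,j,k$,
\begin{align*}
\dim(Z_i\cap Z_j)&\le m-2a-2,\\
\dim(Z_i\cap Z_j\cap F_k)&\le m-2a-3,\\
\dim(Z_i\cap Z_j\cap Z_k)&\le m-3a-3<0 .
\end{align*}
The last inequality holds because $m\le2a+3$ and $a\ge1$. For each unordered pair $\{i,j\}$, put
\[
\Gamma_{ij}=(Z_i\cap Z_j)\setminus\bigcup_{k\neq i,j}\Int Y_k,
\]
and let $\Gamma$ be the union of these compact polyhedra. They are pairwise disjoint. Each is finite if $m$ is even and has dimension at most $1$ if $m$ is odd. For $k\ne i,j$, the polyhedron $\Gamma_{ij}$ misses $Z_k$ and meets $Y_k$ in a finite subset of $F_k$.

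We claim that
\begin{equation}\label{eq:almost}
M=\Gamma\ \cup\ \bigcup_k\bigl(\Int Y_k\setminus Z_k\bigr).
\end{equation}
Suppose that $x$ lies in none of the sets $\Int Y_k\setminus Z_k$. Then $x$ lies in no $\Int P_k$, by \eqref{eq:good}. By \eqref{eq:double}, it lies in $\Int Y_i\cap\Int Y_j$ for some $i\ne j$, and hence in $Z_i\cap Z_j$. For $k\ne i,j$ we then have $x\notin Z_k$, and so $x\notin\Int Y_k$. Thus $x\in\Gamma_{ij}$.

\medskip
\noindent\emph{Step 3. Distributing the uncovered set.}
We assign the parts of $\Gamma_{ij}$ to labels other than $i$ and $j$.

If $m$ is even or $M$ is simply connected, choose a label $k\ne i,j$ and assign all of $\Gamma_{ij}$ to it. This is possible since $\ell\ge3$.

Otherwise $\ell\ge4$, and we choose two distinct labels $k,k'\notin\{i,j\}$. Triangulate $\Gamma_{ij}$ so that the finitely many points of $\Gamma_{ij}\cap(Y_k\cup Y_{k'})$ are vertices. Assign the closed middle third of every edge to $k'$, and the closure of the rest of $\Gamma_{ij}$ to $k$.

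For each label $k$, let $G_k$ be the union of the parts assigned to it. Then $\Gamma=\bigcup_kG_k$ and $G_k\cap Z_k=\emptyset$. We claim that
\begin{equation}\label{eq:add}
C\cup G_k\text{ is engulfable for every compact subpolyhedron }C\subseteq Y_k\setminus Z_k .
\end{equation}
The set $C$ is engulfable by \eqref{eq:good}. If $m$ is even or $M$ is simply connected, the claim follows from Lemma~\ref{l:enlarge}(b). In the remaining case, the polyhedra $\Gamma_{ij}$ being disjoint, every component of $G_k$ is a tree that meets $Y_k$ in at most one point. Hence $C\cup G_k$ collapses to the union of $C$ and a finite set. The claim then follows from both parts of Lemma~\ref{l:enlarge}.

\medskip
\noindent\emph{Step 4. Passing to compact sets.}
For each $k$, triangulate $M$ so that $Y_k$, $Z_k$, and $G_k$ are full subcomplexes, and let $N_k$ be the derived neighborhood of $G_k$. It is disjoint from $Z_k$. By \eqref{eq:almost}, the open sets $\Int Y_k\setminus Z_k$ and $\Int N_k$, for $1\le k\le\ell$, cover $M$. We may therefore choose compact subpolyhedra $C_k$ such that
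\[
N_k\cap Y_k\subseteq C_k\subseteq Y_k\setminus Z_k,
\qquad
M=\bigcup_k(C_k\cup N_k).
\]

We have $C_k\cup N_k\searrow C_k\cup G_k$. To see this, consider the simplices $\sigma$ that meet $G_k$ and are contained in neither $G_k$ nor $Y_k$. In order of decreasing dimension, collapse each cell $\sigma\cap N_k$ from its face on the frontier of $N_k$. That face is free, because the interior of $\sigma$ misses $C_k$ and all cofaces of $\sigma$ have already been treated. What remains is $C_k\cup G_k\cup(N_k\cap Y_k)=C_k\cup G_k$.

By \eqref{eq:add} and Lemma~\ref{l:enlarge}(a), each of the $\ell$ sets $C_k\cup N_k$ is engulfable.
\end{proof}

\begin{remark}
The restriction on $\ell$ is used only in Step 3. It matches the inequality $\sum_i(n_i+1)\ge m+1$ under which \cite[\S5]{Sa} constructs fillings whose $i$-th piece has handles of index at most $n_i$. Near a doubly covered point, two labels may use handles of index up to $a$, while the other labels are only known to accept $0$-handles. The inequality becomes $2(a+1)+(\ell-2)\ge m+1$, which means $\ell\ge3$ for even $m$ and $\ell\ge4$ for odd $m$.
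\end{remark}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The implications $\textup{(i)}\Rightarrow\textup{(ii)}\Rightarrow\textup{(iii)}$ hold by definition. Proposition~\ref{prop:transfer} gives $\textup{(iii)}\Rightarrow\textup{(iv)}$, and Theorem~\ref{th:sufficiency} gives $\textup{(iv)}\Rightarrow\textup{(i)}$.

Suppose that $M$ is smooth and carries the PL structure of a smooth triangulation. By a theorem of Munkres \cite{Mu}, a smooth manifold that is PL homeomorphic to $\R^m$ is diffeomorphic to $\R^m$. Applying this to the interiors of the balls in (i) gives (v), and (v) implies (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:invariance}]
We use two known facts. A closed manifold with $\cat\le2$ is a homotopy sphere, and hence is homeomorphic to a sphere by the topological Poincar\'e conjecture. A closed manifold of dimension at least $3$ with $\cat\le3$ has free fundamental group \cite{GG,DKR}.

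Suppose that $b=\ball(M')<\ball(M)$. Then $M$ and $M'$ are not homeomorphic, so $m\ge3$ and $b\ge3$. If $m=3$, then $\ball(M)\le4$, so $b=3$ and the fundamental group is free. By the prime decomposition and the Poincar\'e conjecture, such a $3$-manifold is a connected sum of $S^2$-bundles over $S^1$. It is determined by its fundamental group and orientability, which is a contradiction. Thus $m\ge4$.

Theorem~\ref{th:main} with $\ell=\max\{b,4\}$ now forces $b=3$ and $\ball(M)=4$. In particular, $\pi_1(M)$ is free. The theorem cannot apply with $\ell=3$, so $m$ is odd and $\pi_1(M)$ is nontrivial.
\end{proof}

\section{Comparison with the Lusternik--Schnirelmann category}\label{s:ls}

We first record an elementary lower bound.

\begin{lemma}\label{l:puncture}
If $M$ is a closed connected manifold of positive dimension and $p\in M$, then $\ball(M)\ge\cat(M\setminus\{p\})+1$.
\end{lemma}

\begin{proof}
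Let $B_1,\ldots,B_\ell$ be a minimal cover by open balls. By homogeneity, we may assume that $p$ lies in the nonempty compact set $A_1\subset B_1$ of points covered only by $B_1$. Pushing radially away from $p$ inside $B_1$ deforms the identity of $M\setminus\{p\}$ to a map $r$ whose image misses $A_1$. The balls $B_2,\ldots,B_\ell$ lie in $M\setminus\{p\}$ and cover this image. Their preimages under $r$ form a categorical cover of $M\setminus\{p\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ls}]
Put $c=\cat(M)$. If $c=2$, then $M$ is homeomorphic to a sphere and $\ball(M)=2$. If $c\ge3$ and $m\le3$, then $\ball(M)\le m+1\le c+1$. So assume that $c\ge3$ and $m\ge4$.

Let $U_1,\ldots,U_c$ be a categorical open cover with a subordinate partition of unity $\rho_1,\ldots,\rho_c$, and put
\[
U_{c+1}=\bigcup_{i=1}^c\{x\in M:\rho_i(x)>1/2\}.
\]
This is a disjoint union of categorical open sets, so it is categorical because $M$ is connected. A point that lies in only one of $U_1,\ldots,U_c$ has some $\rho_i$ equal to $1$, and hence lies in $U_{c+1}$. Thus $U_1,\ldots,U_{c+1}$ cover every point twice. With empty anchors, this cover is anchored at any PL ball. Since $c+1\ge4$, Theorem~\ref{th:main} gives $\ball(M)\le c+1$.

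Spheres attain the lower bound. For the upper bound, Iwase \cite[\S3]{Iw} constructs an $S^2$-bundle $N$ over $S^{10}$ that, in our normalization, has $\cat(N)=\cat(N\setminus\{p\})=3$. By Lemma~\ref{l:puncture} and the bound just proved, $\ball(N)=4$.
\end{proof}

\end{document}
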